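\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cT{\mathcal{T}}
\newcommand\cK{\mathcal{K}}
\newcommand\cX{\mathcal{X}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\cN{\mathcal{N}}
\newcommand\vp{\varphi}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Remarks}{Remarks}

\title{Relative equilibria with a hole for the Euler--Poisson equations and their fission}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a uniformly rotating self-gravitating gas with connected support need not be axisymmetric. For the pressure $\rho^\gamma$ with $1<\gamma<2$ and every large $m$, solid tori with $m$-fold symmetry bifurcate from an axisymmetric ring. When $\gamma>6/5$ we follow the branch through a change of topology: the ring is pinched at $m$ points and splits into $m$ stars, which then recede to infinity.
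\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a self-gravitating gas whose density $\rho$ and velocity $v$ obey the Euler--Poisson system in $\R^3$,
\begin{equation}\label{EP}
\left\lbrace
\begin{array}{l}
\partial_t\rho+\operatorname{div}(\rho v)=0,\\[2pt]
\rho(\partial_t v+v\cdot\nabla v)+\nabla p(\rho)=\rho\nabla U,\\[2pt]
U=\rho*\frac{1}{4\pi|x|}.
\end{array}
\right.
\end{equation}
It is the basic model of a Newtonian star, and the usual pressure laws are the polytropic ones, $p(\rho)=\rho^\gamma$. A \emph{relative equilibrium} is a solution that turns rigidly about the $x_3$ axis with a constant angular velocity $\Omega$. Writing $r^2=x_1^2+x_2^2$, it is described by a nonnegative density $\rho\in C^1_c(\R^3)$ such that
\begin{equation}\label{RE}
\nabla p(\rho)=\rho\,\nabla\Big(U+\frac12\Omega^2r^2\Big).
\end{equation}
We call $\{\rho>0\}$ the \emph{body} of the equilibrium.

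For a homogeneous liquid, Jacobi's ellipsoids show that a single rotating body can lose its axial symmetry. Poincar\'e \cite{Po} found further bifurcations and suggested that a sequence of equilibria could end with the division of the body. This became known as the fission hypothesis. Liquid rings were studied by Poincar\'e, Dyson \cite{Dy} and Lichtenstein \cite{Lic}, and Eriguchi and Hachisu \cite{EH} computed sequences of several liquid bodies that approach a ring-like shape.

Much less is known for a gas. The computations of James \cite{Ja} indicate that a bifurcation of Jacobi type occurs only when $\gamma$ exceeds about $2.24$, which excludes the usual values $4/3$ and $5/3$. Gaseous cylinders and rings were studied formally and numerically by Ostriker \cite{Os}. The rigorous existence theory for a single star, by variational methods \cite{AB,Li}, by perturbation of a spherical star \cite{He,JM,SW1} or by global continuation \cite{SW2}, produces axisymmetric densities. Equilibria without axial symmetry were obtained by McCann \cite{Mc}, by Campos, del Pino and Dolbeault \cite{CPD} in the kinetic setting, and by Jang and Seok \cite{JS}. They all consist of several widely separated bodies. To the best of our knowledge, two questions have remained open. Can a gaseous equilibrium with a connected body fail to be axisymmetric? Can a continuous family of equilibria lead from one body to several?

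We answer both questions affirmatively. A density is called $m$-fold symmetric if it is invariant under the rotation of angle $2\pi/m$ about the $x_3$ axis. Pairs $(\rho,\Omega)$ are given the topology of $L^\infty(\R^3)\times\R$.

\begin{theorem}\label{main}
Let $1<\gamma<2$ and $p(\rho)=\rho^\gamma$. There is an integer $N$ such that, for every $m\geq N$, the system \eqref{EP} has a connected family of $m$-fold symmetric relative equilibria with the following properties.
\begin{itemize}
\item[(1)] The family contains an axisymmetric equilibrium whose body is a solid torus. This equilibrium is a limit of members of the family which are not axisymmetric and whose bodies are solid tori.
\item[(2)] If $\gamma>6/5$, the family contains an equilibrium made of $m$ topological balls, each touching its two neighbours at one point. It also contains an arc of equilibria made of $m$ separate stars at the vertices of a regular polygon. Along this arc the radius of the polygon tends to infinity and each star converges to a spherical Lane--Emden star.
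\end{itemize}
\end{theorem}

\begin{Remarks}\leavevmode
\begin{itemize}
\item Theorem \ref{precise} below is more precise. It locates the bifurcation, gives the asymptotics of $\Omega$, and covers general pressure laws, including that of white dwarfs.
\item The exponent $6/5$ is sharp for this mechanism. If $\gamma\le 6/5$, the ring does not split as $m\to\infty$ with its radius of order $m$; see Theorem \ref{precise}\,(5).
\item The maximal density is constant along our family. If $\gamma\ne4/3$, one can fix the total mass instead, by the scaling $(\rho,\Omega)\mapsto(\lambda^{2/(2-\gamma)}\rho(\lambda\,\cdot),\lambda^{1/(2-\gamma)}\Omega)$.
\item The result concerns equilibria issued from thin rings. We say nothing about their stability, about small $m$, or about the fission of a spheroid. The family is connected, but we do not prove that all of it is a curve.
\end{itemize}
\end{Remarks}

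The starting point of the proof is Renault's construction \cite{Re} of rotating patches with a hole for the surface quasi-geostrophic equation, which builds on \cite{HHH}. There the solutions bifurcate from an annulus. The linearized operator is computed frequency by frequency from the Fourier coefficients $\Lambda_n(b)$ of the kernel $1/|x|$ between two circles, and an integral formula for $\Lambda_n$ provides the monotonicity that singles out one frequency. Gravitation has the same kernel, and two coaxial circles in space interact through the same coefficients. The formula shows that the kernel acting on $m$-fold symmetric densities is a superposition of Poisson kernels. Hence the problem preserves monotonicity in the angle, and in the monotone class the first frequency alone decides where bifurcation occurs.

We take a ring of radius $R=m\ell$ and use $\ell$ as the parameter. In Section \ref{eqs} we write \eqref{RE} as a fixed point equation, and in Section \ref{reg} we show that this equation is continuous up to $m=\infty$, where the ring becomes a straight periodic column. Section \ref{columns} gives a priori information on all monotone columns. In Section \ref{lin} we study the linearized operator and conclude by an index argument.

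Several other ideas are borrowed. The index argument follows Rabinowitz \cite{Ra} and Dancer \cite{D1}, and angular monotonicity was used for the global bifurcation of vortex patches in \cite{HMW}. The bifurcation of a column reflects the instability found by Chandrasekhar and Fermi \cite{CF}. It is analogous to Dancer's periodic solutions \cite{D2} of $\Delta u-u+u^p=0$. Periodic surfaces were bent into large tori, for the liquid drop model and by a different method, in \cite{PMZ}.

We shall use the following notation.
\begin{itemize}
\item $\T=\R/2\pi\Z$, and $D=\{y\in\R^2:|y|<A\}$ for a radius $A$ to be chosen.
\item $\|\cdot\|$ is the supremum norm, and $C,c$ are positive constants independent of $m$.
\item For a function $u(y,\vp)$ we set $\bar u(y)=\frac1{2\pi}\int_\T u\,d\vp$ and $u_1(y)=\frac1\pi\int_\T u\cos\vp\,d\vp$.
\end{itemize}

\section{Equilibrium equations}\label{eqs}

We describe the gas by the function $f$ that gives the density in terms of the enthalpy. Throughout the paper we assume that
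\begin{equation}\tag{F}\label{F}
f\in C^1(\R),\qquad f=0\ \text{ on }(-\infty,0],\qquad f'>0\ \text{ on }(0,\infty).
\end{equation}
The pressure is defined by $p(f(a))=F(a):=\int_0^af$. The law $p=\rho^\gamma$ with $1<\gamma<2$ corresponds to $f(a)=c\,a_+^q$ with $q=1/(\gamma-1)>1$. For fission we shall also need the following hypothesis.
\begin{equation}\tag{H}\label{H}
\text{The equation $-\Delta u=f(u)$ has no solution in $\R^3$ with $0<u\le1$.}
\end{equation}
It holds for $f(a)=c\,a_+^q$ with $1<q<5$, that is $6/5<\gamma<2$, by the theorem of Gidas and Spruck \cite{GS}. It also holds whenever $f(a)\ge ca^3$ on $(0,1]$, because $-\Delta u\ge cu^3$ has no positive solution in $\R^3$ \cite[\S8]{QS}. This covers the white dwarf law $f(a)=c(a^2+a_0a)^{3/2}$.

Suppose that $\rho$ is compactly supported in an open set $\cN$ and that
\begin{equation}\label{enth}
\rho=f(u),\qquad u=U+\frac12\omega r^2+\text{const}\qquad\text{in }\cN.
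\end{equation}
Then $\nabla p(\rho)=\rho\nabla u$. If $\omega>0$, this is \eqref{RE} with $\Omega=\sqrt\omega$.

Let $m$ be an integer, let $\ell>0$, and assume that $R:=m\ell>2A$. We take for $\cN$ the tube parametrized by
\[
X(y,\vp)=\Big((R+y_1)\cos\frac\vp m,\ (R+y_1)\sin\frac\vp m,\ y_2\Big),\qquad y\in D.
\]
Functions on $\overline D\times\T$ are identified with $m$-fold symmetric functions on $\overline\cN$, and densities are extended by zero. We set
\[
P_{m,\ell}\,\rho=U\circ X-U(X(0,0)).
\]
We also allow $m=\infty$. In that case $1/R=0$, the tube is straight, and $X(y,\vp)=(y_1,z,y_2)$ with $z=\ell\vp$. We write functions in the variables $(y,\vp)$ or $(y,z)$ as convenient, and define
\[
P_{\infty,\ell}\,\rho(x)=\frac1{4\pi}\int\Big(\frac1{|x-x'|}-\frac1{|x'|}\Big)\rho(x')\,dx',\qquad x\in\R^3.
\]

We determine $\omega$ and the constant in \eqref{enth} by requiring $u(0,0)=1$ and $\partial_{y_1}u(0,0)=0$. Since $r=R+y_1$, this leads to the equation $u=\cT_{m,\ell}(u)$, where
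\begin{equation}\label{T}
\cT_{m,\ell}(u)=1+P_{m,\ell}f(u)-\beta(u)\Big(y_1+\frac{y_1^2}{2R}\Big),\qquad \beta(u)=\partial_{y_1}\big[P_{m,\ell}f(u)\big](0,0).
\end{equation}
For finite $m$, a fixed point which is negative on $\partial D\times\T$ solves \eqref{enth} with $\omega=-\beta(u)/R$. The sign of $\omega$ will be checked at the end.

\section{Tools}

\subsection{The fixed point index}
Let $K$ be a closed convex subset of a Banach space and let $O$ be relatively open in $K$. Let $T:\overline O\to K$ be continuous, with relatively compact image and no fixed point on the relative boundary of $O$. Then an integer $i(T,O,K)$ is defined, with the following properties \cite[\S11]{Am}.
\begin{itemize}
\item It vanishes when $T$ has no fixed point. It does not change when $O$ is replaced by a smaller open set containing the same fixed points.
\item If $O$ is relatively open in $[a,b]\times K$ and a compact homotopy $T_t$ has no fixed point on the boundary of $O$, then the index of $T_t$ on the slice $O_t$ does not depend on $t$.
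\item If $T$ takes its values in a closed linear subspace $E\subset K$, then $i(T,O,K)=i(T,O\cap E,E)$. The latter is the Leray--Schauder degree of $I-T$. It equals $\pm1$ if there is exactly one fixed point and $I-DT$ is invertible on $E$ at that point.
\end{itemize}
We also need two facts from topology \cite[Chapter V]{Na}. First, if no component of a compact metric space meets two given closed sets, then the space is the union of two disjoint compact sets, each containing one of them. Second, if $\Gamma$ is a nonempty closed subset of a compact connected metric space $C$, then the closure of every component of $C\setminus\Gamma$ meets $\Gamma$.

\subsection{Function spaces}
Let $\cX$ be the space of continuous functions on $\overline D\times\T$ that are even in $y_2$ and in $\vp$. Let $\cX_0$ be the subspace of functions independent of $\vp$, and set
\[
\cK=\big\{u\in\cX:\ u(y,\cdot)\text{ is nonincreasing on }[0,\pi]\text{ for every }y\big\}.
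\]
This is a closed convex set containing $\cX_0$. For $u\in\cK$ we have
\[
u_1(y)=\frac2\pi\int_0^{\pi/2}\big(u(y,\vp)-u(y,\pi-\vp)\big)\cos\vp\,d\vp.
\]
Thus $u_1\ge0$, and $u_1\equiv0$ only if $u\in\cX_0$. The same formula for $f(u)$ and the mean value theorem give
\begin{equation}\label{first}
\Big(\min_\vp f'(u(y,\vp))\Big)u_1(y)\le\big(f(u)\big)_1(y)\le\Big(\max_\vp f'(u(y,\vp))\Big)u_1(y).
\end{equation}

\subsection{Fourier coefficients of the kernel}
For $0<b<1$ we have the classical expansion
\begin{equation}\label{Lambda}
\frac1{|1-be^{i\theta}|}=\sum_{n\in\Z}b\Lambda_{|n|}(b)e^{in\theta},\qquad
b\Lambda_n(b)=\frac1\pi\int_0^b\frac{\sigma^n\,d\sigma}{\sqrt{\sigma(b-\sigma)(1-b\sigma)}}.
\end{equation}
Up to the change of variable $\sigma=bx$, this is the representation of $\Lambda_n$ used in \cite[\S5.2]{Re}. We denote by $K_0$ the modified Bessel function, so that $\frac1{2\pi}K_0(k|y|)$ is the kernel of $(-\Delta+k^2)^{-1}$ in $\R^2$.

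\begin{lemma}\label{kernel}
For $m\le\infty$ one has
\[
P_{m,\ell}\,\rho(y,\vp)=\mathrm{const}+\int_D\int_\T G(y,y',\vp-\vp')\rho(y',\vp')\,d\vp'dy',
\]
where, for $y\ne y'$, the function $G(y,y',\cdot)$ is even and strictly decreasing on $[0,\pi]$. If $m=\infty$, then with $d=|y-y'|$,
\begin{equation}\label{Ginf}
G=\frac1{4\pi^2}\Big(-\log d+2\sum_{n\ge1}K_0(nd/\ell)\cos n\vp\Big),\qquad \partial_dG<0.
\end{equation}
\end{lemma}

\begin{proof}
The Poisson kernel $\Pi_\sigma(\vp)=\sum_{n\in\Z}\sigma^{|n|}e^{in\vp}=\frac{1-\sigma^2}{1-2\sigma\cos\vp+\sigma^2}$ is strictly decreasing on $[0,\pi]$ for $0<\sigma<1$.

Let $m$ be finite. Put $r=R+y_1$ and $r'=R+y_1'$, and define $b\in(0,1)$ by $(1-b)^2/b=d^2/(rr')$. With $\theta=(\vp-\vp')/m$,
\[
|X(y,\vp)-X(y',\vp')|^2=d^2+2rr'(1-\cos\theta)=\frac{rr'}b|1-be^{i\theta}|^2.
\]
Only the multiples of $m$ in \eqref{Lambda} act on an $m$-fold symmetric density. Therefore
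\[
G=\frac1{4\pi}\sqrt{\frac{br'}r}\sum_{n\in\Z}b\Lambda_{|n|m}(b)e^{in\vp}
=\frac1{4\pi^2}\sqrt{\frac{br'}r}\int_0^b\frac{\Pi_{\sigma^m}(\vp)\,d\sigma}{\sqrt{\sigma(b-\sigma)(1-b\sigma)}},
\]
which is strictly decreasing in $\vp$.

For $m=\infty$, summing the Newtonian kernel over the periods gives
\[
\partial_dG=-\frac{\ell}{4\pi}\sum_{j\in\Z}\frac{d}{(d^2+\ell^2(\vp+2\pi j)^2)^{3/2}}<0.
\]
The Fourier series in \eqref{Ginf} comes from $\int_\R(d^2+z^2)^{-1/2}\cos kz\,dz=2K_0(kd)$. Since $K_0(a)=\int_1^\infty e^{-as}(s^2-1)^{-1/2}ds$, the derivative $\partial_\vp G$ is a positive superposition of the functions $\partial_\vp\Pi_{e^{-ds/\ell}}$. It is thus negative on $(0,\pi)$.
\end{proof}

\section{Regularity of the nonlinear functional}\label{reg}

In this section $A$ is fixed, $\ell$ ranges over a compact interval $I\subset(0,\infty)$, and $m$ ranges over $\{m_0,m_0+1,\dots,\infty\}$ with $m_0\min I>2A$. The parameter set is compact for the distance $|1/m-1/m'|+|\ell-\ell'|$.

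\subsection{Continuity and compactness}

\begin{proposition}\label{cont}
The operator $P_{m,\ell}:C(\overline D\times\T)\to C^1(\overline D\times\T)$ is compact, and it depends continuously on $(m,\ell)$ in the operator norm.
\end{proposition}

\begin{proof}
Let $\partial$ be one of $\partial_{y_1},\partial_{y_2},\partial_\vp$. By rotation invariance,
\[
\partial P_{m,\ell}\,\rho(y,\vp)=\int_D\int_\R\Gamma_{m,\ell}(y,y',\psi)\,\rho(y',\vp+\psi)\,d\psi\,dy',
\]
where, with $X=X(y,0)$ and $X'=X(y',\psi)$,
\[
\Gamma_{m,\ell}=-\mathbf 1_{|\psi|<\pi m}\,\frac{R+y_1'}{4\pi m}\,\frac{(X-X')\cdot\partial X}{|X-X'|^3}.
\]
For $m=\infty$ the quotient $(R+y_1')/m$ is replaced by $\ell$. We have $|\partial X|\le C$ and, for $|\psi|<\pi m$,
\[
|X-X'|^2=|y-y'|^2+4rr'\sin^2\frac{\psi}{2m}\ge c\big(|y-y'|^2+\psi^2\big).
\]
Hence $|\Gamma_{m,\ell}|\le C(|y-y'|^2+\psi^2)^{-1}$. These majorants are uniformly integrable on $D\times\R$, with uniformly small tails. Moreover $\Gamma_{m,\ell}$ is continuous in $(m,\ell,y)$, including at $m=\infty$, for almost every $(y',\psi)$. By Vitali's theorem, the map
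\[
(m,\ell,y)\mapsto\Gamma_{m,\ell}(y,\cdot,\cdot)\in L^1(D\times\R)
\]
is continuous on a compact set, hence uniformly continuous. As $P_{m,\ell}\,\rho(0,0)=0$, this gives the continuity in operator norm. Together with the continuity of translations in $L^1$, it also shows that the functions $\partial P_{m,\ell}\,\rho$ with $\|\rho\|\le1$ are equicontinuous. Compactness follows.
\end{proof}

Consequently $\cT_{m,\ell}$ is a $C^1$ map of $\cX$ into itself which preserves $\cX_0$. This map and its derivative depend continuously on $(m,\ell)$, uniformly on bounded sets. Since $f(u)$ is bounded when $u\le2$, the images of $\{u\le2\}$ under all the maps $\cT_{m,\ell}$ lie in one compact subset of $C^1(\overline D\times\T)$.

\subsection{Invariance of the monotone class}

\begin{proposition}\label{mono}
The map $\cT_{m,\ell}$ sends $\cK$ into $\cK$. A fixed point $u\in\cK\setminus\cX_0$ satisfies $\partial_\vp u<0$ for $0<\vp<\pi$.
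\end{proposition}

\begin{proof}
If $\rho\in\cK$ is of class $C^1$ in $\vp$, then
\begin{equation}\label{dphi}
\partial_\vp P_{m,\ell}\,\rho(y,\vp)=\int_D\int_0^\pi\big(G(y,y',\vp-\vp')-G(y,y',\vp+\vp')\big)\partial_\vp\rho(y',\vp')\,d\vp'dy'.
\end{equation}
By Lemma \ref{kernel}, the difference of kernels is positive for $\vp,\vp'\in(0,\pi)$. So \eqref{dphi} is nonpositive on $(0,\pi)$, and negative unless $\rho\in\cX_0$. By density, $P_{m,\ell}$ preserves $\cK$. It remains to note that $f$ is nondecreasing and that the other terms in \eqref{T} do not depend on $\vp$.
\end{proof}

Taking the first Fourier coefficient in \eqref{T} gives
\begin{equation}\label{mode1}
\big(\cT_{m,\ell}(u)\big)_1=\cL_{m,\ell}\big(f(u)\big)_1 .
\end{equation}
Here $\cL_{m,\ell}$ is the integral operator on $C(\overline D)$ whose kernel is $\frac12(r'/r)^{1/2}b^{3/2}\Lambda_m(b)$ for finite $m$, and $\frac1{2\pi}K_0(|y-y'|/\ell)$ for $m=\infty$. These kernels are positive. By Proposition \ref{cont}, $\cL_{m,\ell}$ is norm continuous in $(m,\ell)$. Note also that $\|\cL_{\infty,\ell}\|\le\ell^2$.

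\section{The straight problem}\label{columns}

Let $w$ and $Z$ be the radial solutions of $-\Delta u=f(u)$, in $\R^2$ and in $\R^3$ respectively, which equal $1$ at the origin. Both have negative radial derivative away from the origin. The function $-|y|w'(|y|)$ is positive and nondecreasing, so $w$ vanishes at some radius $r_0$ and is negative beyond it. If $A>r_0$, then $w$ is a fixed point of $\cT_{\infty,\ell}$ for every $\ell$, because it differs from the logarithmic potential of $f(w)$ by a radial harmonic function. Under \eqref{H}, the function $Z$ also vanishes at a finite radius, and $f(Z)$ is the spherical star.

\subsection{Symmetry}

\begin{proposition}\label{sym}
Let $A,\ell>0$, and let $u\in\cK$ be a fixed point of $\cT_{\infty,\ell}$ with $u\le0$ on $\partial D\times\T$. Then $\beta(u)=0$, and \eqref{T} extends $u$ to a $C^2$ solution of $-\Delta u=f(u)$ in $\R^3$. This solution depends only on $|y|$ and $z$, and
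\[
u\le1,\qquad y\cdot\nabla_yu<0\ \text{ for }y\ne0,\qquad D^2_yu\text{ is negative definite at }y=0.
\]
Either $u=w$, or $\partial_zu<0$ for $0<z<\pi\ell$.
\end{proposition}

We call such an extended function a \emph{column} with parameter $\ell$, whatever the value of $A$.

\begin{proof}
The density $\rho=f(u)$, extended by zero, is of class $C^1$, and $\rho\not\equiv0$ because $u(0)=1$. Its potential $V=P_{\infty,\ell}\,\rho$ is $C^2$. Integrating over one period, we have $\int\rho\,\partial_{y_1}V=0$ by antisymmetry of $\partial_{y_1}G$, and $\int\rho\,\partial_{y_1}u=\int\partial_{y_1}F(u)=0$. Hence $\beta(u)\int\rho=0$, and so $u=1+V$. This function is harmonic for $|y|>A$, and it tends to $-\infty$ as $|y|\to\infty$ by \eqref{Ginf}. By the maximum principle it is negative for $|y|>A$. Thus $\rho=f(u)$ everywhere.

We now move planes, in the integral form of \cite{CLO}. Fix a unit vector $e\in\R^2$. Let $\Sigma_\lambda=\{y\cdot e>\lambda\}\subset\R^2\times\T$, let $x^\lambda$ be the reflection of $x$ in $\partial\Sigma_\lambda$, and put $v_\lambda(x)=u(x^\lambda)-u(x)$. For $x\in\Sigma_\lambda$,
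\begin{equation}\label{mp}
v_\lambda(x)=\int_{\Sigma_\lambda}\big(G(x-x')-G(x^\lambda-x')\big)\big(\rho(x'^\lambda)-\rho(x')\big)\,dx',
\end{equation}
and the first factor is positive because $\partial_dG<0$. So $v_\lambda\ge0$ on $\Sigma_\lambda$ for $\lambda\ge A$, whereas $v_\lambda(0)<0$ for $\lambda$ very negative. Let $\lambda_0$ be the smallest number such that $v_\lambda\ge0$ on $\Sigma_\lambda$ for all $\lambda\ge\lambda_0$.

Suppose that $v_{\lambda_0}\not\equiv0$. Then $v_{\lambda_0}>0$ in $\Sigma_{\lambda_0}$ by \eqref{mp}. Hence the measure of
\[
E_\lambda=\{x\in\Sigma_\lambda:\ |y|\le A,\ v_\lambda(x)<0\}
\]
tends to zero as $\lambda\uparrow\lambda_0$. On $\Sigma_\lambda$ we have $\rho(x)-\rho(x^\lambda)\le C|v_\lambda(x)|\mathbf 1_{E_\lambda}(x)$. Since $G$ is locally integrable, \eqref{mp} gives $\sup_{E_\lambda}|v_\lambda|\le o(1)\sup_{E_\lambda}|v_\lambda|$. So $E_\lambda$ is empty for $\lambda$ close to $\lambda_0$, and then $v_\lambda\ge0$ by \eqref{mp}. This contradicts the definition of $\lambda_0$. Therefore $u$ is symmetric about $\partial\Sigma_{\lambda_0}$.

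For $\lambda>\lambda_0$ the function $v_\lambda$ is nonnegative and superharmonic in $\Sigma_\lambda$. It is not identically zero, since otherwise $\rho$ would be periodic in the direction $e$. Hopf's lemma gives $\partial_eu<0$ on $\partial\Sigma_\lambda$. As $\nabla u(0)=0$, we must have $\lambda_0=0$. This holds for every $e$, so $u$ is radial and strictly decreasing in $y$, and $u\le u(0)=1$. The function $-\partial_eu$ is positive and superharmonic in $\Sigma_0$ and vanishes on its boundary. Hopf's lemma now gives $\partial_e^2u<0$ at $y=0$.

Finally, if $u$ does not depend on $z$, then $u=w$ by uniqueness for the radial equation. Otherwise $\partial_zu<0$ for $0<z<\pi\ell$ by \eqref{dphi}, which is valid for all $y\in\R^2$.
\end{proof}

\subsection{A priori information}

A column satisfies $1-u\ge0$ and $|\Delta u|\le f(1)$ in $\R^3$. The Harnack inequality and Schauder estimates therefore give
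\begin{equation}\label{harnack}
\|u\|_{C^{2,1/2}(B(x,s))}\le C(s)\qquad\text{whenever }u(x)\ge0,
\end{equation}
with a constant that depends only on $s$ and $f$. The same bound holds for locally uniform limits of columns.

\begin{proposition}\label{apriori}\leavevmode
\begin{itemize}
\item[(1)] For every $\ell_1>0$ there is $A_0(\ell_1)$ such that all columns with $\ell\le\ell_1$ are negative for $|y|\ge A_0(\ell_1)$.
\item[(2)] Assume \eqref{H}. If $u_k\ne w$ are columns with $\ell_k\to\infty$, then $u_k\to Z$ in $C^2_{\rm loc}(\R^3)$.
\item[(3)] If $f(a)=c\,a_+^q$ with $q\ge5$, every column is positive on the axis $y=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) By \eqref{harnack}, $u\ge1/2$ for $|y|,|z|\le c$. Hence the mean of $f(u)$ over a period is at least $f(1/2)\min(1,c/\pi\ell_1)$ for $|y|\le c$. Integrating the radial equation $-\Delta\bar u=\overline{f(u)}$, we get
\[
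\bar u(y)\le1-c_1\log(|y|/c)\qquad\text{for }|y|\ge c,
\]
with $c_1>0$ depending only on $f$ and $\ell_1$. On the other hand, \eqref{Ginf} gives
\[
|u-\bar u|\le\frac{f(1)}\pi\sum_{n\ge1}\int_{\R^2}K_0(n|y|/\ell)\,dy=\frac{\pi^2}3\ell^2f(1).
\]
These two bounds prove (1).

(2) By \eqref{harnack}, a subsequence converges in $C^2_{\rm loc}$ to an entire solution $u$ with $u\le u(0)=1$. It is a nonincreasing function of $|y|$ and of $|z|$. Let $e$ be the unit vector of the $y_1$ axis or of the $z$ axis. The function $-\partial_eu_k$ solves $-\Delta h=f'(u_k)h$ and is positive for $0<x\cdot e<\pi\ell_k$. Testing this equation with $\xi^2/h$ and letting $k\to\infty$, we find
\begin{equation}\label{stable}
\int f'(u)\xi^2\le\int|\nabla\xi|^2\qquad\text{for all }\xi\in C_c^\infty(\{x\cdot e>0\}).
\end{equation}

We claim that $u$ is negative somewhere on the half-line $\R_+e$. Suppose not. By \eqref{harnack} and monotonicity, $u(\cdot+je)$ converges in $C^2_{\rm loc}$, as $j\to\infty$, to a solution $u^\infty$ with $u^\infty(0)\ge0$. This solution is constant in the direction $e$ and satisfies \eqref{stable} for all $\xi\in C_c^\infty(\R^3)$. Stretching $\xi$ in the direction $e$, we see that \eqref{stable} holds for $u^\infty$ in the plane $e^\perp$. Logarithmic cut-off functions in this plane give $f'(u^\infty)\equiv0$. So $u^\infty$ is nonpositive and harmonic, and $u^\infty(0)\ge0$ forces $u^\infty\equiv0$. By monotonicity and evenness, $u\ge0$ in $\R^3$. Then $0<u\le1$ by the strong maximum principle, which contradicts \eqref{H}.

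The claim and the monotonicity of $u$ show that $f(u)$ has compact support. The difference between $u$ and the Newtonian potential of $f(u)$ is harmonic and bounded above, hence constant. The moving plane argument of Proposition \ref{sym} now applies to every direction of $\R^3$, with $1/4\pi|x|$ in place of $G$. It shows that $u$ is radial about the origin, so $u=Z$. As the limit is unique, the whole sequence converges.

(3) Otherwise $u\ne w$, and $u\le0$ on the planes $z=\pm\pi\ell$. In the slab $|z|<\pi\ell$ we have $x\cdot\nabla u<0$ for $x\ne0$. For $0<\delta<1$, the set $B_\delta=\{u>\delta,\ |z|<\pi\ell\}$ is a bounded $C^2$ domain whose closure lies in the slab. Pohozaev's identity reads
\[
3\int_{B_\delta}\big(F(u)-F(\delta)\big)-\frac12\int_{B_\delta}(u-\delta)f(u)=\frac12\int_{\partial B_\delta}|\nabla u|\,(-x\cdot\nabla u).
\]
As $\delta\to0$, the left side tends to $c\big(\frac3{q+1}-\frac12\big)\int_{|z|<\pi\ell}u_+^{q+1}\le0$. The integrand on the right is positive. The part of $\partial B_\delta$ near a fixed point of $\{u=0,\ z=0\}$, where $x\cdot\nabla u<0$, contributes at least a positive constant. This is a contradiction.
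\end{proof}

\section{Study of the linearized operator}\label{lin}

We first treat the frequency zero, which yields the axisymmetric rings. The same argument in dimension three yields the polygons of distant stars. We then turn to the nonzero frequencies and prove the main theorem.

\subsection{Linearized operator}

\begin{lemma}\label{nondeg}
Let $n=2$ and $\zeta=w$, or assume \eqref{H} and let $n=3$ and $\zeta=Z$. Let $E$ be the fundamental solution of $-\Delta$ in $\R^n$. If $h$ is continuous, $h-E*(f'(\zeta)h)$ is affine, $h(0)=0$ and $\nabla h(0)=0$, then $h=0$.
\end{lemma}

\begin{proof}
The coefficient $h_j(s)$, $s=|x|$, of $h$ along a spherical harmonic of degree $j$ solves
\[
h_j''+\frac{n-1}sh_j'-\frac{j(j+n-2)}{s^2}h_j+f'(\zeta)h_j=0.
\]
A nonzero solution that is bounded near $0$ behaves there like $as^j$ with $a\ne0$. The conditions at the origin thus give $h_j=0$ for $j=0,1$.

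Let $j\ge2$ and suppose that $a>0$. The function $\psi=-\zeta'$ is positive and solves the equation of degree one. Therefore
\[
\big(s^{n-1}(h_j'\psi-h_j\psi')\big)'=\big(j(j+n-2)-(n-1)\big)s^{n-3}h_j\psi .
\]
It follows that $h_j/\psi$ is positive and increasing on $(0,\infty)$. But $f'(\zeta)$ has compact support, so $h_j=O(s^{2-n-j})$ and $\psi=cs^{1-n}$ for large $s$. Hence $h_j/\psi\to0$, a contradiction.
\end{proof}

\begin{proposition}\label{rings}
Let $A>r_0$ and let $I\subset(0,\infty)$ be a compact interval. There is $\eta_0>0$ such that, for large $m$ and all $\ell\in I$, the map $\cT_{m,\ell}$ has exactly one fixed point $w_{m,\ell}\in\cX_0$ with $\|w_{m,\ell}-w\|\le\eta_0$. It is continuous in $\ell$, it tends to $w$ uniformly in $\ell$ as $m\to\infty$, and $I-D\cT_{m,\ell}(w_{m,\ell})$ is invertible on $\cX_0$.
\end{proposition}

\begin{proof}
On $\cX_0$ the map $\cT_{\infty,\ell}$ does not depend on $\ell$. An element of $\cX_0$ in the kernel of $I-D\cT_{\infty,\ell}(w)$ extends to $\R^2$ as a function satisfying the hypotheses of Lemma \ref{nondeg}. So this operator is injective on $\cX_0$, and it is invertible by the Fredholm alternative. We conclude by Proposition \ref{cont} and the implicit function theorem.
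\end{proof}

Assume \eqref{H}, and fix a ball $B$ centred at $0$ such that $Z<0$ on $\partial B$. Let $v\in C(\overline B)$ be a function of $\xi=x-(R,0,0)$, even in $\xi_2$ and $\xi_3$. Let $U$ be the potential of $f(v)\mathbf 1_B$ together with its $m-1$ rotated copies, written in the variable $\xi$. With the normalization of Section \ref{eqs}, equation \eqref{enth} for these $m$ bodies becomes
\begin{equation}\label{poly}
v=1+U-U(0)-\partial_1U(0)\Big(\xi_1+\frac{\xi_1^2+\xi_2^2}{2R}\Big)\quad\text{in }\overline B,\qquad\omega=-\frac{\partial_1U(0)}R.
\end{equation}
The next result is close to that of \cite{CPD}. What we need is uniqueness, and uniformity in $m$.

\begin{proposition}\label{polygons}
Assume \eqref{H}. There are $\eta_1,\ell_2>0$ such that, for all $m\ge2$ and $\ell\ge\ell_2$, equation \eqref{poly} has exactly one solution $v_{m,\ell}$ with $\|v_{m,\ell}-Z\|\le\eta_1$. It is continuous in $\ell$ and tends to $Z$ in $C^1(\overline B)$ as $\ell\to\infty$. It defines a relative equilibrium made of $m$ separate balls.
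\end{proposition}

\begin{proof}
The centre of the $j$-th copy is at distance $2R\sin(\pi j/m)\ge4\ell\min(j,m-j)$ from $(R,0,0)$. So the copies contribute at most $C\ell^{-2}\|f(v)\|$ to $\nabla U$ in $B$, and $1/R\le1/\ell$. As $\ell\to\infty$, the right side of \eqref{poly} therefore converges, with its derivative in $v$ and uniformly in $m$, to the same expression with no copies and $1/R=0$. The limit map has the fixed point $Z$, which is nondegenerate by Lemma \ref{nondeg}. The implicit function theorem gives $v_{m,\ell}$ and its convergence. If $\ell_2$ is large, $v_{m,\ell}$ is negative on $\partial B$ and its positivity set is a small $C^1$ perturbation of a ball.

It remains to see that $\omega>0$. Integrating $\rho\,\partial_1v=\partial_1F(v)$ over the first body gives
\[
\omega\int\rho\,x_1=-\int\rho\,\partial_1U.
\]
The body exerts no net force on itself. The $j$-th copy is its image under the reflection $S_j$ in the plane through the origin with normal $n_j=(-\sin\frac{\pi j}m,\cos\frac{\pi j}m,0)$. After symmetrization in $x$ and $x'$, the force exerted by this copy is
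\[
\frac1{8\pi}\iint\frac{(S_jx-x)+(S_jx'-x')}{|S_jx'-x|^3}\rho(x)\rho(x')\,dx\,dx' .
\]
For $\ell_2$ large the first body lies in $\{x\cdot n_j<0\}$, so this force is a positive multiple of $n_j$. Its first component is negative, and hence $\omega>0$.
\end{proof}

\subsection{Monotonicity of the eigenvalues}
Put $W=f'(w)$ and $\kappa=\max_{[0,2]}f'$. By \eqref{Ginf}, the part of $D\cT_{\infty,\ell}(w)$ at a frequency $n\ge1$ is
\[
h\mapsto(-\Delta+n^2/\ell^2)^{-1}(Wh).
\]
For $k>0$, let $\mu(k)$ be the largest eigenvalue of the compact self-adjoint operator $W^{1/2}(-\Delta+k^2)^{-1}W^{1/2}$ on $L^2(\{W>0\})$. Its kernel is positive, so $\mu(k)$ is simple and has a positive eigenfunction $g$. The function $e_k=(-\Delta+k^2)^{-1}(W^{1/2}g)$ is continuous and positive on $\R^2$, and
\begin{equation}\label{eig}
(-\Delta+k^2)^{-1}(We_k)=\mu(k)e_k.
\end{equation}
Since $K_0$ is strictly decreasing and $K_0(0^+)=\infty$, the continuous function $\mu$ is strictly decreasing and $\mu(0^+)=\infty$. Also $\mu(k)\le\kappa/k^2$. There is thus a unique $\ell_*>0$ such that
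\[
\mu(1/\ell_*)=1,\qquad\text{and it satisfies }\kappa\ell_*^2\ge1.
\]
At $\ell=\ell_*$ the first frequency is critical, and all higher frequencies have $\mu(n/\ell_*)<1$. In the class $\cK$ no other value of $\ell$ matters, as we now show.

\begin{lemma}\label{isolated}
Let $A>r_0$ and $\bar\ell\ne\ell_*$. There is $\eta>0$ with the following property. Let $m\ge1/\eta$, $|\ell-\bar\ell|\le\eta$, and let $u\in\cK$ satisfy $\|u-w\|\le\eta$.
\begin{itemize}
\item[(1)] If $\bar\ell<\ell_*$ and $u=\cT_{m,\ell}(u)$, then $u\in\cX_0$.
\item[(2)] If $\bar\ell>\ell_*$ and $u=\cT_{m,\ell}(u)+t\cos\vp$ with $t\ge0$, then $t=0$ and $u\in\cX_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e=e_{1/\bar\ell}$. Let $W_-(y)$ and $W_+(y)$ be the minimum and the maximum of $f'$ on $[w(y)-\eta,w(y)+\eta]$. They converge uniformly to $W$ as $\eta\to0$.

(1) Here $\mu(1/\bar\ell)<1$. By \eqref{eig} and the continuity of $\cL_{m,\ell}$, for small $\eta$ we have $\cL_{m,\ell}(W_+e)\le\mu'e$ on $\overline D$ with some $\mu'<1$. Let $a=\max(u_1/e)$. By \eqref{first} and \eqref{mode1},
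\[
u_1\le\cL_{m,\ell}(W_+u_1)\le a\mu'e.
\]
Hence $a=0$ and $u\in\cX_0$.

(2) Now $\mu(1/\bar\ell)>1$, and for small $\eta$ we have $\cL_{m,\ell}(W_-e)\ge\mu'e$ with some $\mu'>1$. Let $a=\min(u_1/e)\ge0$. Then
\[
u_1\ge\cL_{m,\ell}(W_-u_1)+t\ge a\mu'e+t.
\]
At a point where the minimum is attained, this forces $a=t=0$. So $u_1=\cL_{m,\ell}(f(u))_1$ vanishes somewhere. The kernel is positive and $(f(u))_1\ge0$, so $(f(u))_1\equiv0$. Hence $u_1\equiv0$ and $u\in\cX_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\ell_0>0$ with $\kappa\ell_0^2<1$, so that $\ell_0<\ell_*$. Define the relatively open subset of $\cK$
\[
\cO=\big\{u\in\cK:\ \max u<2,\ \ u<0\text{ on }\partial D\times\T\big\}.
\]
The \emph{neck value} of $u$ is $\nu(u)=\max_{y\in\overline D}u(y,\pi)$. We shall deduce Theorem \ref{main} from the following statement.

\begin{theorem}\label{precise}
Assume \eqref{F}. Let $\ell_1>\ell_*$ and $A\ge A_0(\ell_1)$. For every large $m$ there is a compact connected set $\cC_m\subset[\ell_0,\ell_1]\times\cO$ of solutions of $u=\cT_{m,\ell}(u)$ with the following properties.
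\begin{itemize}
\item[(1)] Each element of $\cC_m$ is a relative equilibrium. If $M$ is its mass and $R=m\ell$, then
\[
\Omega^2=\frac{M\log m}{8\pi^2R^3}\Big(1+O\Big(\frac1{\log m}\Big)\Big).
\]
\item[(2)] The body is a solid torus if $\nu(u)>0$. It consists of $m$ balls, each touching its two neighbours at one point, if $\nu(u)=0$. It consists of $m$ balls with disjoint closures if $\nu(u)<0$.
\item[(3)] The elements that are not axisymmetric are dense in $\cC_m$, and one of them has $\ell=\ell_1$. The set $\cC_m$ also contains axisymmetric elements. These have $\nu=1$ and $\ell=\ell_*+o(1)$ as $m\to\infty$.
\item[(4)] Assume \eqref{H}, and let $\ell_1$ and then $A$ be large enough. Then any element with $\ell=\ell_1$ that is not axisymmetric has $\nu<0$, and it is the equilibrium given by $v_{m,\ell_1}$.
\item[(5)] If $f(a)=c\,a_+^q$ with $q\ge5$, then $\nu>0$ on $\cC_m$.
\end{itemize}
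\end{theorem}

\begin{proof}
Let $S_m$ be the set of $(\ell,u)\in[\ell_0,\ell_1]\times\overline\cO$ such that $u=\cT_{m,\ell}(u)$. It is compact by Proposition \ref{cont}. Note that $A>r_0$, since $w$ is a column. For large $m$, the set $S_m$ contains the curve
\[
\Gamma_m=\{(\ell,w_{m,\ell}):\ \ell_0\le\ell\le\ell_1\}.
\]

\emph{Step 1. Limits as $m\to\infty$.} Let $m_k\to\infty$ and $(\ell_k,u_k)\in S_{m_k}$. By Proposition \ref{cont}, along a subsequence $\ell_k\to\ell$ and $u_k$ converges in $C^1$ to a fixed point $u\in\overline\cO$ of $\cT_{\infty,\ell}$. This is a column. By Propositions \ref{sym} and \ref{apriori}\,(1), $u\le1$ and $u<0$ on $\partial D\times\T$, so $u\in\cO$.

The convergence holds in $C^2$. Indeed, the densities $\rho_k$ are bounded in $C^1(\R^3)$, and $|\nabla U_k|\le C$ in $\R^3$ because $|\cN\cap B(x,s)|\le C\min(s,s^3)$. Interior Schauder estimates then bound $u_k$ in $C^{2,1/2}$.

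Arguing by contradiction, we obtain three facts for large $m$. First, $S_m\subset[\ell_0,\ell_1]\times\cO$. Second, the axisymmetric elements of $S_m$ are exactly those of $\Gamma_m$. This is because $w$ is the only column independent of $z$, so that Proposition \ref{rings} applies. Third, for $(\ell,u)\in S_m$ there is a continuous function $\vp\mapsto y(\vp)\in D$ such that
\begin{equation}\label{star}
(y-y(\vp))\cdot\nabla_yu(y,\vp)<0\qquad\text{for all }y\in\overline D\setminus\{y(\vp)\}.
\end{equation}
To see \eqref{star}, note that by Proposition \ref{sym} and the $C^2$ convergence, $u_k(\cdot,\vp)$ is uniformly concave on a fixed small disc. It has there a unique critical point, which tends to $0$. Outside this disc $y\cdot\nabla_yu_k\le-c$.

\emph{Step 2. Shape of the body.} Let $(\ell,u)\in S_m$ and $h(\vp)=\max_yu(y,\vp)$. By \eqref{star}, the section $\{u(\cdot,\vp)>0\}$ is a star-shaped disc compactly contained in $D$ when $h(\vp)>0$. The set $\{u(\cdot,\vp)\ge0\}$ is a point when $h(\vp)=0$, and is empty when $h(\vp)<0$. Since $\nabla_yu(0,0)=0$, we have $y(0)=0$ and $h(0)=1$. The function $h$ is even. It is constant if $u\in\cX_0$, and strictly decreasing on $[0,\pi]$ otherwise, by Proposition \ref{mono}. As $h(\pi)=\nu(u)$, this proves (2) on all of $S_m$. Assertion (5) follows from Step 1 and Proposition \ref{apriori}\,(3).

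\emph{Step 3. Angular velocity.} Let $(\ell,u)\in S_m$. Multiply $\nabla F(u)=\rho\nabla(U+\frac12\omega r^2)$ by $x$ and integrate over $\cN$. Since $\int\rho\,x\cdot\nabla U=-\frac12\int\rho U$, we get
\begin{equation}\label{virial}
\omega\int\rho r^2=\frac12\int\rho U-3\int_\cN F(u),\qquad 0\le F(u)\le2\rho.
\end{equation}
Cut $\cN$ into $m$ congruent cells. Each has mass $M/m$, and $c\le M/m\le C$ because $u(0,0)=1$ and $u$ is bounded in $C^1$. A point of one cell is at distance $2R\sin(\pi j/m)+O(1)$ from the points of the $j$-th next cell. Any bounded number of cells contributes $O(1)$ to $U$. Hence, uniformly in $\cN$,
\[
U=\frac{M}{4\pi m}\sum_{j=1}^{m-1}\frac1{2R\sin(\pi j/m)}+O(1)=\frac{M\log m}{4\pi^2R}+O(1).
\]
Inserting this and $r=R+O(1)$ in \eqref{virial} gives the formula in (1) for $\omega$. In particular $\omega>0$ for large $m$, and (1) holds on $S_m$.

\emph{Step 4. The index at $\ell_0$.} For large $m$ we have $\kappa\|\cL_{m,\ell_0}\|<1$. Consider the homotopy
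\[
u\mapsto\cT_{m,\ell_0}\big(\bar u+t(u-\bar u)\big),\qquad 0\le t\le1,
\]
which maps $\overline\cO$ into $\cK$. By \eqref{first} and \eqref{mode1}, a fixed point in $\overline\cO$ satisfies $\|u_1\|\le\kappa\|\cL_{m,\ell_0}\|\,\|u_1\|$. It thus lies in $\cX_0$, is a fixed point of $\cT_{m,\ell_0}$, and equals $w_{m,\ell_0}$. At $t=0$ the map takes its values in $\cX_0$. By Proposition \ref{rings}, we conclude that $w_{m,\ell_0}$ is the only fixed point of $\cT_{m,\ell_0}$ in $\overline\cO$ and that its index in $\cK$ is $\pm1$.

\emph{Step 5. The index at $\ell_1$.} Apply Lemma \ref{isolated} with $\bar\ell=\ell_1$, decreasing $\eta$ so that $\eta\le\eta_0$. For large $m$, consider the homotopy $\cT_{m,\ell_1}+t\cos\vp$, $0\le t\le1$, on $\{u\in\cK:\|u-w\|\le\eta\}$. Its only fixed point is $w_{m,\ell_1}$, at $t=0$, and this point lies in the open ball. There is no fixed point at $t=1$. Hence $w_{m,\ell_1}$ is isolated and its index in $\cK$ is $0$.

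\emph{Step 6. The continuum.} By Step 5, the set $S'=\{(\ell_1,u)\in S_m: u\ne w_{m,\ell_1}\}$ is compact. Suppose that the component $C$ of $S_m$ containing $\Gamma_m$ does not meet $S'$. Then $S_m$ is the union of two disjoint compact sets, one containing $\Gamma_m$ and the other containing $S'$. A small neighbourhood of the first set in $[\ell_0,\ell_1]\times\cO$ has no fixed point on its boundary. Its slice at $\ell_0$ contains only the fixed point $w_{m,\ell_0}$, and its slice at $\ell_1$ only $w_{m,\ell_1}$. Homotopy invariance gives $\pm1=0$, which is absurd.

So $C$ meets $S'$. Let $\cC_m$ be the closure of a component of $C\setminus\Gamma_m$ that contains a point of $S'$. It is compact and connected, it meets $\Gamma_m$, and its non-axisymmetric elements are dense. If $(\ell_m,w_{m,\ell_m})\in\cC_m$, then $w_{m,\ell_m}\to w$, and these points are limits of non-axisymmetric solutions. By Lemma \ref{isolated}, the sequence $\ell_m$ has no accumulation point other than $\ell_*$. This proves (3).

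\emph{Step 7. Fission.} Assume \eqref{H}. By Proposition \ref{apriori}\,(2), we may take $\ell_1\ge\ell_2$ so large that $\overline B\subset\{|z|<\pi\ell_1\}$ and that every column $u\ne w$ with parameter $\ell_1$ satisfies
\[
\|u-Z\|_{C(\overline B)}\le\eta_1/2,\qquad u<0\ \text{ on }\partial B.
\]
By monotonicity in $|y|$ and $|z|$, such a column is negative on $\{|z|\le\pi\ell_1\}\setminus B$. We also take $A$ larger than the radius of $B$.

Let $m_k\to\infty$ and let $(\ell_1,u_k)\in S_{m_k}$ be non-axisymmetric. By Step 5, $\|u_k-w\|\ge\eta$. By Step 1, a subsequence converges to a column $u\ne w$. Moreover $X(y,\vp)-(R,0,0)\to(y_1,\ell_1\vp,y_2)$ uniformly for $|\vp|\le\pi$. So, for large $k$, we have $\nu(u_k)<0$, and the part of the body in the cell $|\vp|\le\pi$ lies in $(R,0,0)+B$. In the variable $\xi$, the function $u_k$ then solves \eqref{poly} and is within $\eta_1$ of $Z$ on $\overline B$. By Proposition \ref{polygons} it equals $v_{m_k,\ell_1}$. Since the sequence was arbitrary, (4) holds for all large $m$.
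\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{precise} with $f(a)=c\,a_+^q$ and $q=1/(\gamma-1)$. The map $(\ell,u)\mapsto(\rho,\Omega)$ is continuous, so $\cC_m$ gives a connected family of relative equilibria. It contains an axisymmetric ring, at which $\nu=1$. This ring is a limit of non-axisymmetric elements, and those close to it have $\nu>0$, so their bodies are solid tori. This proves (1).

If $\gamma>6/5$, then \eqref{H} holds, and we choose $\ell_1$ and $A$ as in Theorem \ref{precise}\,(4). The continuous function $\nu$ takes both the value $1$ and a negative value on the connected set $\cC_m$. It therefore vanishes at some element, whose body consists of $m$ touching balls. Finally, the arc $\{v_{m,\ell}:\ell\ge\ell_1\}$ of Proposition \ref{polygons} starts at an element of $\cC_m$. Adding this arc to the family keeps it connected and proves (2).
\end{proof}

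\end{document}
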